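\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\bk}{\bar\kappa}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\MS}{MS}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Nm}{Nm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ques}[thm]{Question}
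\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolicity of Whitney equisingular families]{Hyperbolicity of Whitney equisingular families with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\colon X\to V$ be a Whitney equisingular family of projective varieties whose geometric generic fiber has a good minimal model. We prove that $V$ is of log general type if $f$ has maximal birational variation. The fibers need not be normal, $\Q$-Gorenstein or log canonical. For arbitrary singularities, we also prove a sharp Arakelov inequality and a stratified version of the theorem of Popa and Schnell on zeros of one-forms. The proofs combine Verdier's condition (w) with the $V$-filtration of mixed Hodge modules. A family of plane cubics shows that Whitney's condition (a) alone is not enough.
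\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:introduction}

This paper concerns the base spaces of families of singular projective varieties over $\C$. Smooth families are well understood: if the fibers have good minimal models and the variation is maximal, then the base is of log general type. This is Viehweg's hyperbolicity conjecture, proved for canonically polarized fibers by \cite{VZ02,CP19} and in the stated generality by \cite{PS17}. A Lefschetz pencil shows that it fails if the fibers may acquire singularities. Park \cite{Par22a} proposed to allow singular fibers but to keep the singularities constant in the sense of Whitney. He proved the conjecture for flat Whitney equisingular families with Gorenstein rational singularities and conjectured its analogue for KSB-stable families. He also pointed out an obstacle to treating general singularities and left it unresolved. We show that no hypothesis on the singularities is needed.

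We fix some notation in order to state the problem. A \emph{Whitney equisingular fibration} is a projective surjective morphism $f\colon X\to V$ to a smooth variety, with geometrically integral generic fiber, together with a Whitney stratification of $X$ whose strata are all smooth over $V$. We write $X^\circ$ for the dense stratum and $n$ for the relative dimension. We choose a smooth projective compactification $Y$ of $V$ such that $D:=Y\setminus V$ is a simple normal crossing (snc) divisor. We denote Viehweg's birational variation by $\Var(f)$ and Nakayama's numerical dimension by $\kappa_\sigma$.

\begin{ques}\label{ques:hyperbolicity}
Let $f\colon X\to V$ be a Whitney equisingular fibration whose geometric generic fiber is birational to a good minimal model. If $\Var(f)=\dim V$, is $V$ of log general type?
\end{ques}

Our main result answers this question. It also gives a numerical form of the inequality conjectured by Kebekus and Kov\'acs \cite{KK08} for smooth families, for which see \cite{Taj20}.

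\begin{thm}\label{thm:main}
Let $f\colon X\to V$ be a Whitney equisingular fibration whose geometric generic fiber is birational to a good minimal model.
\begin{enumerate}
\item If $\Var(f)=\dim V$, then $V$ is of log general type.
\item If $K_Y+D$ is pseudoeffective, then $\Var(f)\le\kappa_\sigma(K_Y+D)$.
\end{enumerate}
\end{thm}

Thus such a fibration over $\PP^1$, over $\mathbb A^1$ or over a semi-abelian variety is birationally isotrivial. The theorem applies, for example, to families with isolated hypersurface singularities which move along disjoint sections with constant Milnor sequences, since these are Whitney equisingular by \cite{Tei73}. In \cite{Par22a}, these singularities have to be rational.

Theorem \ref{thm:main} comes from a bound on direct images which makes no use of minimal models. Let $\bar X$ be a smooth projective compactification of $X^\circ$ with snc boundary $\Delta$ such that $f$ induces a morphism $\bar f\colon\bar X\to Y$. For $m\ge1$, let
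\[
\cF_m:=\bar f_*\cO_{\bar X}\bigl(m(K_{\bar X}+\Delta)\bigr)\otimes\cO_Y\bigl(-m(K_Y+D)\bigr).
\]

\begin{thm}\label{thm:arakelov}
Let $f\colon X\to V$ be a Whitney equisingular fibration and $\cE\subseteq\cF_m$ a nonzero coherent subsheaf.
\begin{enumerate}
\item If $c_1(\cE)$ is big, then $V$ is of log general type.
\item If $K_Y+D$ is pseudoeffective, then so is
\[
\frac{mn}{2}(K_Y+D)-\frac{c_1(\cE)}{\rk\cE}.
\]
\end{enumerate}
\end{thm}

For semistable families over curves which are smooth over $V$, part (2) is the Arakelov inequality of \cite{VZ06}. For smooth and snc families over bases of higher dimension, see \cite{She26,Ara26a,Ara26b}. Our contribution is the class of families, not the constant. A different extension of Viehweg's conjecture, to Gorenstein families under an additional positivity hypothesis, is given in \cite{KT21}.

We state two further consequences of the method. The logarithmic Kodaira dimension $\bk$ of a singular variety means that of a resolution.

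\begin{coro}\label{coro:superadditivity}
Let $f\colon X\to V$ be a Whitney equisingular fibration, $U\subseteq X$ an open subset containing $X^\circ$, and $U_y$ a very general fiber of $U\to V$. If $\bk(U)\ge0$, then $K_Y+D$ is pseudoeffective and
\[
\bk(U)\le\bk(U_y)+\kappa_\sigma(K_Y+D).
\]
In particular, if $U$ is of log general type, then so is $V$.
\end{coro}

For smooth and log smooth morphisms, this is the numerical form of Popa's superadditivity conjecture \cite{Pop21}, see \cite{Par22b,Cam22,OAI26c}.

\begin{thm}\label{thm:one-forms}
Let $X$ be a projective variety with a Whitney stratification and $a\colon X\to A$ a morphism to an abelian variety. Let $\Gamma\subseteq H^0(A,\Omega_A^1)$ be a linear subspace such that the pullback of each nonzero element of $\Gamma$ to each stratum has no zeros. Then
\[
\dim\Gamma\le\dim X-\bk(X^\circ).
\]
\end{thm}

For smooth $X$ with a single stratum, this is the theorem of \cite{PS14}. For snc pairs, see \cite{Wei20}.

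Two difficulties separate these statements from the known ones.

\begin{enumerate}
\item A resolution of $X$ need not be smooth over $V$, and the definition of Whitney equisingularity does not provide a simultaneous resolution. Applying the smooth theory to a resolution only shows that $K_Y+D+D'$ is big, where $D'$ is a new discriminant over which we have no control.

\item The construction in \cite{Par22a} twists the intersection complex of $X$ by a line bundle and maps it to the Hodge module of a cyclic cover. It needs the lowest Hodge piece of the intersection complex to be a line bundle whose powers carry the pluricanonical forms. For general singularities, the sheaves of pluricanonical forms pushed forward from a resolution are not the powers of any line bundle, and they need not be reflexive.
\end{enumerate}

\subsection*{Sketch of the proof of Theorem \ref{thm:main}}
Following \cite{VZ02,PS14,PS17}, we take an $m$-th root $\eta$ of an $m$-canonical form and regard it as a section of the lowest Hodge piece of a Hodge module. The characteristic variety of this module depends on the zeros of the form, so we cannot control it. We only bound the support $\MS(\eta)$ of the graded submodule generated by $\eta$, and we do so without comparing it with the intersection complex. The following theorem is the main new ingredient. Its terms are explained in Definitions \ref{defi:admissible} and \ref{defi:root}.

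\begin{thm}[=Theorem \ref{thm:microsupport}]\label{main thm:microsupport}
Let $X$ be a closed subvariety of a smooth variety $W$, with a Whitney stratification. Let $\eta$ be a root of a pluricanonical form on $X^\circ$ which is admissible over $W$. Then $\MS(\eta)$ is contained in the union of the conormal bundles of the strata.
\end{thm}

We prove it one stratum at a time. On $X^\circ$, it is a direct computation. Along a smaller stratum $S$, Verdier's condition (w) gives equations for the conormal bundles of the larger strata which involve only the symbols of vector fields \emph{tangent to $S$}. By induction, powers of these equations annihilate $\eta$ away from $S$. Such vector fields lift to the blowup of $S$ and preserve the $V$-filtration along the exceptional divisor. The relevant step of this filtration has no torsion, even after taking Hodge graded pieces, so the relations also hold along $S$.

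After pushing forward to $Y$, Theorem \ref{main thm:microsupport} says that the iterated Kodaira--Spencer images of $\eta$ have no poles along any divisor in $V$. The curvature of the Hodge metric then gives a Viehweg--Zuo sheaf with poles only along $D$, and we conclude by \cite{CP19}.

\begin{rem}
The existence of good minimal models has been announced in \cite{OAI26a,OAI26b}. We do not use it. If it is granted, the hypothesis of Theorem \ref{thm:main} just says that the general fiber is not uniruled, and $\kappa_\sigma(K_Y+D)$ can be replaced by $\bk(V)$ throughout.
\end{rem}

Finally, we show that the hypothesis and the constant above cannot be improved in the obvious ways.

\begin{thm}\label{thm:counterexamples}
Theorem \ref{thm:main} is false for stratifications which only satisfy Whitney's condition \textup{(a)}, already for a family of plane cubics over $\mathbb G_m$. For all $m,n\ge1$, Theorem \ref{thm:arakelov}\textup{(2)} is false with any constant smaller than $mn/2$.
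\end{thm}

\section{Preliminaries}\label{sec:preliminaries}

All varieties are integral and quasi-projective over $\C$. All $\cD$-modules are algebraic right $\cD$-modules.

\begin{defi}
A \emph{Whitney stratification} of $X$ is a finite partition into smooth connected locally closed subvarieties which satisfies Whitney's conditions (a) and (b), and such that the closure of each stratum is a union of strata.
\end{defi}

For complex varieties, Whitney's conditions are equivalent to Verdier's condition (w) by \cite[Chapter V]{Tei82}, see also \cite{HM83}. We use this in the following form. Let $X\subseteq W$ with $W$ smooth, let $z$ be a point of a stratum $S$, and let $(t,x)$ be local coordinates on $W$ at $z$ with $S=\{x=0\}$. Then there is a constant $C$ such that
\begin{equation}\label{eq:verdier}
|\tau|\le C\,|x|\,|\xi|
\end{equation}
for every covector $\sum\tau_i\,dt_i+\sum\xi_j\,dx_j$ which is conormal to a stratum at a point $(t,x)$ close to $z$. Indeed, (w) says that the distance from $\partial_{t_i}$ to the tangent space of that stratum is $O(|x|)$. This gives $|\tau|\le C'|x|(|\tau|+|\xi|)$, and \eqref{eq:verdier} follows for small $|x|$.

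Whitney's conditions are preserved by products, transversal intersections and \'etale pullbacks, and they imply the condition on closures once the strata are replaced by their connected components, see \cite[Chapters I and II]{GWPL76}. In particular, let $f\colon X\to V$ be a Whitney equisingular fibration, and let $X^{(r)}$ be the closure of $X^\circ\times_V\dots\times_VX^\circ$ in the $r$-fold fiber product of $X$. Then $X^{(r)}\to V$ is a Whitney equisingular fibration of relative dimension $rn$, because products of strata are transversal to the diagonal of $V^r$.

\begin{defi}\label{defi:admissible}
Let $h\colon Z\to W$ be a morphism with $Z$ smooth. A rational $m$-canonical form $s$ on $Z$ is \emph{logarithmic over $W$} if $\ord_E(s)\ge-m$ for every prime divisor $E$, on any smooth birational model of $Z$, which has a center on $W$. It is \emph{admissible over $W$} if it is moreover regular on $Z$.
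\end{defi}

If $\bar Z\supseteq Z$ is smooth and projective over $W$ with snc boundary $E$, then the admissible forms are the sections of $\omega_{\bar Z}(E)^{\otimes m}$. A form is logarithmic if and only if its pullback under a dominant generically finite map is, since $\ord_E(s)+m$ gets multiplied by a ramification index.

Now let $W$ be smooth as well. We denote by $(\cM_h,F)$ the filtered $\cD_W$-module underlying the mixed Hodge module $\cH^0h_*\Q^H_Z[\dim Z]$. We shift indices so that the filtration on $\omega_Z$ starts at $F_0$. We need the following facts from \cite{Sai88,Sai90}. The first two follow from the construction of direct images and their strictness under projective morphisms.

\begin{enumerate}
\item[(H1)] We have $F_{-1}\cM_h=0$. The natural $\cO_W$-linear map $c_h\colon h_*\omega_Z\to\cM_h$ given by $\eta\mapsto\eta\otimes1$ identifies the sheaf of admissible top forms with $F_0\cM_h$. If a vector field $\tilde v$ on $Z$ lifts a vector field $v$ on $W$, then $c_h(\eta)v=-c_h(d\iota_{\tilde v}\eta)$.

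\item[(H2)] If $h$ is affine and quasi-finite, then $h_*$ is exact by \cite[Corollaire 4.1.3]{BBD82}. Thus, for a projective morphism $q\colon W\to W_1$ of smooth varieties, $(\cM_{qh},F)$ is the zeroth cohomology of the strict complex $q_+(\cM_h,F)$. The map $c_q\colon q_*\cM_h\to\cM_{qh}$ given by $u\mapsto u\otimes1$ preserves $F$ and sends $c_h(\eta)$ to $c_{qh}(\eta)$. If $\tilde v$ lifts $v$ under $q$, then $c_q(u\tilde v)=c_q(u)v$.

\item[(H3)] Let $(\cM,F)$ underlie a mixed Hodge module on $W$, and let $t$ belong to a system of \'etale coordinates. The $V$-filtration $\sV_\alpha\cM$ along $\{t=0\}$ is increasing, exhaustive and discretely indexed by $\Q$. It is preserved by functions and by vector fields tangent to $\{t=0\}$, and $t\partial_t-\alpha$ is nilpotent on $\gr^{\sV}_\alpha\cM$. We have $\sV_\alpha t\subseteq\sV_{\alpha-1}$ and $\sV_\alpha\partial_t\subseteq\sV_{\alpha+1}$. By \cite[3.2.1]{Sai88},
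\begin{align}
(F_k\sV_\alpha\cM)\,t&=F_k\sV_{\alpha-1}\cM&&\text{for }\alpha<0,\label{eq:t}\\
(F_k\gr^{\sV}_\alpha\cM)\,\partial_t&=F_{k+1}\gr^{\sV}_{\alpha+1}\cM&&\text{for }\alpha>-1.\label{eq:dt}
\end{align}
Morphisms of mixed Hodge modules are strict for $F$. This applies in particular to the variation morphism $t\colon\gr^{\sV}_0\cM\to\gr^{\sV}_{-1}\cM$.
\end{enumerate}

We write $\eta$ for $c_h(\eta)$ when $\eta$ is admissible.

\begin{defi}\label{defi:root}
Let $X^\circ\to W$ be a morphism of smooth varieties and $s$ an $m$-canonical form on $X^\circ$ which is admissible over $W$. A \emph{root} of $s$ consists of an \'etale morphism $\nu\colon Z\to X^\circ$ such that $h\colon Z\to W$ is affine, and a top form $\eta$ on $Z$ with $\eta^{\otimes m}=\nu^*s$. Then $\eta$ is admissible. Its \emph{microsupport} $\MS_h(\eta)\subseteq T^*W$ is the support of the $\Sym T_W$-submodule of $\gr^F\cM_h$ generated by $\eta$.
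\end{defi}

Roots exist: take a finite extension of $\C(X^\circ)$ over which $s$ is an $m$-th power, and let $Z$ be a sufficiently small affine model of it. A root remains a root over any open subset of $W$.

We use the following results of Campana and P\u aun.

\begin{thm}[{\cite[Theorems 1.3, 7.6 and 7.11]{CP19}}]\label{thm:CP}
Let $Y$ be a smooth projective variety and $D$ a reduced snc divisor.
\begin{enumerate}
\item If $K_Y+D$ is pseudoeffective, then every torsion-free quotient of $\Omega^1_Y(\log D)$ has pseudoeffective determinant.
\item Let $N$ be a line bundle which injects into $\Omega^1_Y(\log D)^{\otimes k}$ for some $k\ge0$. If $N+p(K_Y+D)$ is pseudoeffective for some integer $p>0$, then $K_Y+D$ is pseudoeffective. If $N$ is big, then $K_Y+D$ is big.
\end{enumerate}
\end{thm}

Finally, let $N$ and $N'$ be $\Q$-divisors on $Y$ and $c>0$ a rational number. By \cite[Proposition V.2.7]{Nak04},
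\begin{equation}\label{eq:nakayama}
cN-N'\text{ is pseudoeffective}\quad\Longrightarrow\quad\kappa(N')\le\kappa_\sigma(N).
\end{equation}

\section{Hyperbolicity of Whitney equisingular families}\label{sec:hyperbolicity}

This section contains the proofs of all the positive results. We begin by extracting what we need from (H3).

\begin{lemma}\label{lem:V}
In the setting of \textup{(H3)}, assume that $F_{-1}\cM=0$ and that $t$ acts bijectively on $\cM$. Let $u$ be a germ of a section of $\cM$.
\begin{enumerate}
\item We have $F_0\cM\subseteq\sV_0\cM$ and $\sV_{-1}\cM=(\sV_0\cM)\,t$.
\item If $u\in\sV_0\cM$ and $ut^l\in F_k\cM$ for some $l\ge0$, then $u\in F_k\cM$.
\item If $u\in F_k\cM$ and $u\partial_t^l\in F_{k+l-1}\cM$ for some $l\ge0$, then $u\in F_k\sV_{-1}\cM+F_{k-1}\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $t\partial_t-\alpha$ is nilpotent on $\gr^{\sV}_\alpha$, the operator $t$ is injective on $\gr^{\sV}_\alpha$ for $\alpha\ne0$, and $\partial_t$ is injective on it for $\alpha\ne-1$. The first fact gives $\sV_{-1}t^{-1}\subseteq\sV_0$. By \eqref{eq:dt} and $F_{-1}=0$, we have $F_0\gr^{\sV}_\alpha=0$ for $\alpha>0$. This proves (1).

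For (2), we can assume that $l=1$. By the strictness of the variation morphism, there is $u_1\in F_k\sV_0$ with $(u-u_1)t\in F_k\sV_{<-1}$. By \eqref{eq:t}, this element equals $u_2t$ for some $u_2\in F_k\sV_{<0}$. Since $t$ is injective, $u=u_1+u_2\in F_k$.

For (3), suppose that $u\in\sV_\alpha$ with $\alpha>-1$. The map $\partial_t^l\colon\gr^{\sV}_\alpha\to\gr^{\sV}_{\alpha+l}$ is injective, and it maps $F_{k-1}$ onto $F_{k+l-1}$ by \eqref{eq:dt}. Thus the class of $u$ lies in $F_{k-1}\gr^{\sV}_\alpha$. After subtracting an element of $F_{k-1}$, which preserves the hypothesis, we have $u\in\sV_{<\alpha}$. We reach $\sV_{-1}$ after finitely many steps.
\end{proof}

The next theorem is the only place where we use the inequality \eqref{eq:verdier}. The absence of torsion exploited in Step 3 is related to the results of \cite{CD23} on $V$-filtrations in higher codimension. By blowing up, we only need the case of a divisor.

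\begin{thm}\label{thm:microsupport}
Let $X$ be a closed subvariety of a smooth variety $W$, with a Whitney stratification. Let $s$ be an $m$-canonical form on $X^\circ$ which is admissible over $W$, and let $\eta$ be a root of $s$, defined on $h\colon Z\to W$. Then
\[
\MS_h(\eta)\subseteq\bigcup_ST^*_SW,
\]
where $S$ runs over the strata of $X$.
\end{thm}

\begin{proof}
The ideal of $X$ annihilates $\eta$, so $\MS_h(\eta)$ lies over $X$. We prove by descending induction on $\dim S$ that its part over $S$ is contained in $T^*_SW$. This is a local statement, so we may replace $W$ by an affine neighborhood of a point $z\in S$.

\emph{Step 1.} We first treat $S=X^\circ$. We can assume that $X=X^\circ$ and that $\omega_X$ has a generator $\omega_0$. Write $\eta=u\,\nu^*\omega_0$. Then $u^m$ is the pullback of a regular function on $X$. Hence $u$ is regular on any smooth $\bar Z\supseteq Z$ which is projective over $X$.

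Let $v$ be a vector field on $W$ tangent to $X$, and let $\tilde v$ be its lift to $Z$. The form $\iota_{\tilde v}\eta=u\,\nu^*(\iota_v\omega_0)$ is regular on $\bar Z$, and so is its exterior derivative. By (H1), we get $\eta v\in F_0\cM_h$. Thus the symbol of $v$ annihilates $\eta$ in $\gr^F\cM_h$. These symbols cut out $T^*_XW$ in $T^*W|_X$, which proves the claim for $X^\circ$.

\emph{Step 2.} Now let $S\ne X^\circ$. After shrinking $W$, the stratum $S$ is closed, all other strata have larger dimension, and there are \'etale coordinates $(t,x)$ on $W$ with $S=\{x=0\}$. Let $\Lambda$ be the union of the conormal bundles of the other strata. By induction, the part of $\MS_h(\eta)$ over $W\setminus S$ is contained in $\Lambda$. Fix a covector $\lambda_0=(\tau_0,\xi_0)$ at $z$ with $\tau_0\ne0$. We have to show that $\lambda_0\notin\MS_h(\eta)$.

Let $v_1,\dots,v_e$ be the vector fields $\partial_{t_i}$ and $x_j\partial_{x_{j'}}$. Their symbols define a morphism
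\[
\Theta\colon T^*W\longrightarrow W\times\C^e,\qquad(w,\tau,\xi)\longmapsto(w,\tau,x(w)\otimes\xi),
\]
which is linear on the fibers. The set $\Theta(\Lambda)$ is conic and constructible, so its Zariski closure is its Euclidean closure. By \eqref{eq:verdier}, every point $(z,\tau,\beta)$ of this closure satisfies $|\tau|\le C|\beta|$. Thus the closure does not contain $\Theta(\lambda_0)=(z,\tau_0,0)$. Hence there is a homogeneous polynomial
\[
p=\sum_{|I|=k}p_Iy^I\in\cO(W)[y_1,\dots,y_e]
\]
such that $p\circ\Theta$ vanishes on $\Lambda$ but not at $\lambda_0$. By the Nullstellensatz, after replacing $p$ by a power, $p\circ\Theta$ annihilates $\eta$ in $\gr^F\cM_h$ over $W\setminus S$. The operator
\[
Q:=\sum_{|I|=k}p_I\,v_1^{I_1}\cdots v_e^{I_e}\in F_k\cD_W
\]
has symbol $p\circ\Theta$. So we have
\begin{equation}\label{eq:relation}
\eta Q\in F_{k-1}\cM_h\quad\text{over }W\setminus S.
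\end{equation}

\emph{Step 3.} We extend \eqref{eq:relation} across $S$. Let $b\colon W'\to W$ be the blowup of $S$ and $H:=b^{-1}(S)$, which is a smooth divisor. Since $h(Z)$ is disjoint from $S$, the morphism $h$ lifts to an affine quasi-finite morphism $h'\colon Z\to W'$ whose image is disjoint from $H$. Thus any local equation $\gamma$ of $H$ acts bijectively on $\cM_{h'}$, and Lemma \ref{lem:V} applies along $H$. As $b$ is proper, $\eta$ is a global section of $F_0\cM_{h'}$.

Each $v_i$ preserves the ideal of $S$, so it lifts to a vector field on $W'$ tangent to $H$. Let $Q'$ be the operator obtained from $Q$ by substituting these lifts. By Lemma \ref{lem:V}(1), we have $\eta\in\sV_0\cM_{h'}$, and therefore $\eta Q'\in\sV_0\cM_{h'}$. By \eqref{eq:relation}, the class of $\eta Q'$ in the coherent sheaf $\gr^F_k\cM_{h'}$ is supported on $H$. Thus locally $\eta Q'\gamma^l\in F_{k-1}\cM_{h'}$ for some $l$. Lemma \ref{lem:V}(2) gives $\eta Q'\in F_{k-1}\cM_{h'}$ on all of $W'$. By (H2),
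\[
\eta Q=c_b(\eta Q')\in F_{k-1}\cM_h
\]
on all of $W$. So $p\circ\Theta$ annihilates $\eta$ in $\gr^F\cM_h$. Since it does not vanish at $\lambda_0$, we conclude that $\lambda_0\notin\MS_h(\eta)$.
\end{proof}

We now push this bound forward.

\begin{coro}\label{coro:pushforward}
Let $X$ be a Whitney stratified variety and $f\colon X\to Y_0$ a projective morphism to a smooth variety. Let $\eta$ be a root, defined on $g\colon Z\to Y_0$, of a pluricanonical form on $X^\circ$ which is admissible over $Y_0$. Then for every $(y,\lambda)\in\MS_g(\eta)$, there are a stratum $S$ and a point $x\in S\cap f^{-1}(y)$ such that the pullback of $\lambda$ to $T^*_xS$ is zero.
\end{coro}

\begin{proof}
Embed $X$ in $W=Y_0\times\PP^r$ over $Y_0$. Let $q\colon W\to Y_0$ be the projection and $h\colon Z\to W$ the induced morphism, which is affine and quasi-finite. The direct image under $q$ is computed by the relative Spencer complex. By strictness,
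\[
\gr^F\cM_g\cong R^0q_*\Bigl(\gr^F\cM_h\otimes{\textstyle\bigwedge^{-\bullet}}T_{W/Y_0}\Bigr)
\]
as $\Sym T_{Y_0}$-modules. Let $\cG\subseteq\gr^F\cM_h$ be the submodule generated by $\eta$. The section $\eta$ of the left side comes from $R^0q_*(\cG\otimes\bigwedge^{-\bullet}T_{W/Y_0})$. On $T^*W=T^*Y_0\times T^*\PP^r$, the complex $\cG\otimes\bigwedge^{-\bullet}T_{W/Y_0}$ is the Koszul complex of $\cG$ for the equations of $T^*Y_0\times\PP^r$. Its cohomology is therefore supported on $\MS_h(\eta)\cap(T^*Y_0\times\PP^r)$. Thus $\MS_g(\eta)$ lies in the projection of this set to $T^*Y_0$, and we apply Theorem \ref{thm:microsupport}.
\end{proof}

From now until the proof of Theorem \ref{thm:one-forms}, $f\colon X\to V$ is a Whitney equisingular fibration with $\dim V>0$, and we use the notation of the introduction. Let $R_m$ be the $\C(Y)$-vector space of regular $m$-canonical forms on the generic fiber of $X^\circ\to V$. If $\sigma\in R_m$ and $\epsilon$ is a rational top form on $Y$, then $\sigma\otimes\epsilon^m$ is a rational $m$-canonical form on $X^\circ$. In this way, $\cF_m$ is a subsheaf of the constant sheaf $R_m$. For a prime divisor $P\subseteq Y$, we write $t_P$ for a uniformizer of $\cO_{Y,P}$. \emph{Near $P$} means over some Zariski neighborhood of the generic point of $P$.

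\begin{defi}
A form $\sigma\in R_m$ is \emph{bounded along $P$} if $\sigma\otimes\epsilon_P^m$ is logarithmic near $P$, where $\epsilon_P$ generates $\omega_Y(P)$ near $P$. We use the same definition for fiber products of $X^\circ$, and after a generically finite base change $Y'\to Y$ with $Y'$ normal.
\end{defi}

This notion has good formal properties. Part (3) below is a version in codimension one of Park's logarithmic base change theorem \cite{Par22b}.

\begin{lemma}\label{lem:bounded}
Let $P$ be a prime divisor on $Y$.
\begin{enumerate}
\item The forms bounded along $P$ make up a graded $\cO_{Y,P}$-algebra.
\item Let $Y'\to Y$ be a projective generically finite surjective morphism with $Y'$ normal. A form is bounded along $P$ if and only if its pullback is bounded along every prime divisor $P'\subseteq Y'$ dominating $P$.
\item If $\sigma_1,\dots,\sigma_r\in R_m$ are bounded along $P$, then so is the form $\sigma_1\boxtimes\dots\boxtimes\sigma_r$ on $X^{(r)}$.
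\end{enumerate}
The same statements hold over any such $Y'$ in place of $Y$.
\end{lemma}

\begin{proof}
Part (1) is clear. Part (2) holds because $\epsilon_P$ pulls back to a generator of $\omega_{Y'}(P')$ near $P'$, and being logarithmic can be tested after a generically finite pullback.

For (3), choose a smooth projective model $X_1\to Y$ of $X$ and an snc divisor $\Delta_1$ which contains the preimage of $P$ and the poles of all the $\sigma_i\otimes\epsilon_P^m$. By generic smoothness applied to the strata of $(X_1,\Delta_1)$, the pullback of $\Omega^1_Y(\log P)$ is a subbundle of $\Omega^1_{X_1}(\log\Delta_1)$ near $P$. Thus, locally on $X_1$, we can write $\sigma_i\otimes\epsilon_P^m=a_i(\beta_i\wedge\epsilon_P)^m$ with $a_i$ regular and $\beta_i\in\Omega^n_{X_1}(\log\Delta_1)$. Take a smooth projective model of $X^{(r)}$ on which the projections $p_i$ to $X_1$ are morphisms and $\bigcup p_i^{-1}(\Delta_1)$ is snc. There the form $(\sigma_1\boxtimes\dots\boxtimes\sigma_r)\otimes\epsilon_P^m$ is locally
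\[
\pm\prod_ip_i^*a_i\cdot(p_1^*\beta_1\wedge\dots\wedge p_r^*\beta_r\wedge\epsilon_P)^m,
\]
which is logarithmic.
\end{proof}

Lemma \ref{lem:bounded} does not use equisingularity. The next proposition does.

\begin{prop}\label{prop:stalk}
For every prime divisor $P\subseteq Y$, the stalk of $\cF_m$ at the generic point of $P$ consists exactly of the forms bounded along $P$.
\end{prop}

\begin{proof}
Let $\epsilon$ generate $\omega_Y(D)$ near $P$. A form $\sigma\in R_m$ belongs to the stalk if and only if $s:=\sigma\otimes\epsilon^m$ is admissible near $P$. If $P\subseteq D$, this is the definition of boundedness, since $s$ is automatically regular on $X^\circ$ near $P$.

Assume that $P\not\subseteq D$, and let $t:=t_P$. If $\sigma$ is bounded, then $s/t^m$ is logarithmic. Since $X^\circ\to V$ is smooth, the preimage of $P$ in $X^\circ$ is reduced. So $s$ is regular on $X^\circ$ near $P$, and hence admissible.

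Conversely, let $s$ be admissible near $P$. Choose a root $\eta$, defined on $g\colon Z\to Y$, with $g(Z)\cap P=\emptyset$. All strata are smooth over $V$, so $\MS_g(\eta)$ is contained in the zero section near $P$ by Corollary \ref{coro:pushforward}. Thus $\eta\partial_t^l\in F_{l-1}\cM_g$ for some $l$. Lemma \ref{lem:V}(3) gives $\eta\in\sV_{-1}\cM_g$. Parts (1) and (2) of that lemma then give $\eta t^{-1}\in F_0\cM_g$. By (H1), the form $\eta/t$ is admissible. So $s/t^m$ is logarithmic, and $\sigma$ is bounded.
\end{proof}

We can now construct the Viehweg--Zuo sheaf. We view sections of $\Sym\Omega^1_Y(\log D)$ as polynomial functions on the fibers of $T_Y(-\log D)$, so that they can be differentiated along these fibers.

\begin{prop}\label{prop:VZ}
Let $0\ne\sigma\in R_m$, and let $B=\sum b_PP$ be a divisor on $Y$ such that $t_P^{-b_P}\sigma$ is bounded along $P$ for every prime divisor $P$. Then there is a nonzero graded coherent subsheaf
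\[
\cH\subseteq\bigoplus_{k=0}^n\Sym^k\Omega^1_Y(\log D),
\]
stable under fiberwise differentiation, such that $c_1(\cH)-\frac{\rk\cH}{m}B$ is pseudoeffective.
\end{prop}

\begin{proof}
\emph{Step 1.} We first attach a pure variation of Hodge structure to $\sigma$. Adjoin finitely many $m$-th roots to $\C(X)$ and shrink. This gives an affine open subset $j\colon Y^\circ\hookrightarrow Y$ disjoint from $D\cup\Supp B$, and an \'etale morphism $\nu\colon Z\to X^\circ$ from an affine variety, with the following properties.
\begin{itemize}
\item The morphism $g:=f\nu\colon Z\to Y$ has image $Y^\circ$, and $Z$ is the complement of a relative snc divisor in a smooth projective family over $Y^\circ$.
\item We have $\nu^*\sigma=\zeta^m$ for a relative logarithmic $n$-form $\zeta$ on this family.
\item If $b_P\ne0$, then $t_P$ is a unit on $Y^\circ$ and $g^*t_P^{b_P}=\lambda_P^m$ for a unit $\lambda_P$ on $Z$.
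\end{itemize}
We set $\lambda_P:=1$ if $b_P=0$.

Over $Y^\circ$, the module $\cM_g$ corresponds to the variation of mixed Hodge structure $R^ng_*\Q$, with $F_k\cM_g=\omega_{Y^\circ}\otimes F^{n-k}$. The form $\zeta$ gives a nonzero section of $F^n$. Let $\sW$ be the weight filtration, and let $w$ be minimal such that this section lies in $\sW_w$. Let $\cV$ be the flat bundle of $\gr^{\sW}_wR^ng_*\Q$, and let $\theta$ be the Higgs field of $\gr_F\cV$. The image $\bar\zeta$ of $\zeta$ is a nonzero section of $F^n\cV=\gr^n_F\cV$. Let
\[
\cS:=\bigoplus_{k=0}^n\Sym^kT_Y(-\log D),
\]
and define
\[
\Phi\colon\cS|_{Y^\circ}\longrightarrow\gr_F\cV,\qquad v_1\cdots v_k\longmapsto\theta_{v_1}\cdots\theta_{v_k}\bar\zeta.
\]
After shrinking $Y^\circ$ and $Z$, we can assume that $\Phi$ has constant rank $\rho\ge1$.

The connected components of the fibers of $g$ form a finite \'etale cover $Y_1\to Y^\circ$. Our variations are direct images of variations on $Y_1$, and we give $\cV$ the direct image of a polarization on $Y_1$. Each $\lambda_P$ is a function on $Y_1$. Multiplication by $\lambda_P$ therefore preserves $\sW$ and $F$, commutes with $\theta$, and multiplies Hodge norms by $|t_P|^{b_P/m}$.

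\emph{Step 2.} Let $P$ be a prime divisor in $Y\setminus Y^\circ$, let $t:=t_P$, and let $\xi$ be a section of $\cS$ near $P$. We claim that
\begin{equation}\label{eq:growth}
\|\Phi(\xi)\|=O\bigl(|t|^{b_P/m}\,\bigl|\log|t|\bigr|^{C}\bigr)
\end{equation}
for some $C$, on every small disc transversal to $P$ at a general point.

Let $\epsilon$ generate $\omega_Y(D)$ near $P$. By Proposition \ref{prop:stalk}, the form $t^{-b_P}\sigma\otimes\epsilon^m$ is admissible near $P$. It has the root $\eta:=\lambda_P^{-1}\zeta\otimes\epsilon\in F_0\cM_g$. The functor $j_*$ on mixed Hodge modules is exact, and $\cM_g=j_*j^*\cM_g$. By Step 1, $\eta$ lies in the submodule $j_*(\omega_{Y^\circ}\otimes\sW_w)$. Let $\bar\eta$ be its image in the quotient $\cN:=j_*(\omega_{Y^\circ}\otimes\cV)$. By strictness, the filtration of $\cN$ is induced by that of $\cM_g$. (A similar passage from logarithmic forms to a pure Hodge module is used for lc pairs in \cite[Proposition 3.3]{Men26}.) In particular $\bar\eta\in F_0\cN$, and Lemma \ref{lem:V} applies to $\cN$ along $P$.

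Let $v_1,\dots,v_k$ be sections of $T_Y(-\log D)$ near $P$, and let $u:=\bar\eta v_1\cdots v_k\in F_k\cN$. Over $Y^\circ$, the class of $u$ in $\gr^F_k\cN$ is
\[
\pm\,\epsilon\otimes\lambda_P^{-1}\Phi(v_1\cdots v_k).
\]
Let $\bar\cV$ be Deligne's extension of $\cV$ across $P$ whose residue has eigenvalues in $[0,1)$. Then
\[
\sV_{-1}\cN=\omega_Y\otimes\bar\cV,\qquad\sV_0\cN=\omega_Y(P)\otimes\bar\cV.
\]

If $P\subseteq D$, then the $v_i$ are tangent to $P$, so $u\in\sV_0\cN$ by Lemma \ref{lem:V}(1). If $P\not\subseteq D$, then Corollary \ref{coro:pushforward} gives $\eta\partial_t^l\in F_{l-1}\cM_g$ for some $l$, and hence $\bar\eta\partial_t^l\in F_{l-1}\cN$. Since $\gr^F\cD_Y$ is commutative, we get $u\partial_t^l\in F_{k+l-1}\cN$. By Lemma \ref{lem:V}(3), the class of $u$ has a representative in $F_k\sV_{-1}\cN$.

In both cases, $\lambda_P^{-1}\Phi(v_1\cdots v_k)$ is the class of a section of $F^{n-k}\cV$ which extends to a section of $\bar\cV$. By Schmid's norm estimate \cite[Theorem 6.6]{Sch73}, such a section has Hodge norm $O(|\log|t||^C)$ on a transversal disc. Passing to $\gr_F\cV$ does not increase the norm. This proves \eqref{eq:growth}.

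\emph{Step 3.} The image $\cG$ of $\Phi$ is a $\theta$-stable subbundle of $\gr_F\cV$, so $\det\cG$ has seminegative curvature. We recall the reason, see \cite[Section 7]{Sch73} and \cite{Sim88}. The curvature of $\gr_F\cV$ in a direction $v$, evaluated on a vector $e$, is $\|\theta_ve\|^2-\|\theta_v^*e\|^2$. Let $\pi$ be the orthogonal projection onto $\cG$. The sum over an orthonormal basis of $\cG$ is $\|\pi\theta_v\pi\|^2-\|\pi\theta_v\|^2\le0$, and curvature decreases in subbundles.

Let $\cQ$ be the torsion-free quotient of $\cS$ which extends $\cS|_{Y^\circ}/\ker\Phi$. For a local frame $e$ of $\det\cQ$ and a local equation $\gamma$ of $B$, the function
\[
\varphi:=\log\bigl\|(\textstyle\bigwedge^\rho\Phi)(e)\bigr\|-\frac{\rho}{m}\log|\gamma|
\]
is plurisubharmonic over $Y^\circ$. Near a prime divisor $P\subseteq Y\setminus Y^\circ$, the sheaf $\cQ$ is free and a basis of it lifts to $\cS$. So \eqref{eq:growth} shows that $\varphi+\delta\log|t|\to-\infty$ on each transversal disc, for every $\delta>0$. By the maximum principle, $\varphi$ is bounded on such a disc by its maximum on the boundary circle. Thus $\varphi$ is locally bounded from above at the general points of $P$, and it extends across them as a plurisubharmonic function. It then extends across the remaining set, which has codimension at least two.

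The functions $\varphi$ are the logarithms of the norms of local frames for a singular metric on the $\Q$-line bundle $\det\cQ+\frac\rho mB$. Hence $-c_1(\cQ)-\frac\rho mB$ is pseudoeffective. Let $\cH:=\cQ^\vee\subseteq\cS^\vee$. The kernel of $\Phi$ is a graded ideal of the truncated symmetric algebra $\cS$, and multiplication by a vector is dual to differentiation along it. So $\cH$ has all the required properties.
\end{proof}

The following lemma produces the constant $n/2$.

\begin{lemma}\label{lem:degree}
Let $\cH\subseteq\bigoplus_{k=0}^n\Sym^k\Omega^1_Y(\log D)$ be a coherent subsheaf of rank $\rho$ which is stable under fiberwise differentiation. If $K_Y+D$ is pseudoeffective, then so is $\frac{n\rho}{2}(K_Y+D)-c_1(\cH)$.
\end{lemma}

\begin{proof}
By \cite{BDPP13}, it is enough to intersect with a movable curve class $\alpha$. Let $\mu_1\ge\dots\ge\mu_d$ be the Harder--Narasimhan slopes of $\Omega^1_Y(\log D)$ with respect to $\alpha$, repeated according to rank. Their sum is $(K_Y+D)\cdot\alpha$, and they are nonnegative by Theorem \ref{thm:CP}(1).

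At a general point, choose a basis $x_1,\dots,x_d$ adapted to the Harder--Narasimhan filtration, and give the monomial $x^a$ the weight $\sum a_i\mu_i$. Outside a set of codimension two, this filtration induces a decreasing filtration of $\bigoplus_{k\le n}\Sym^k\Omega^1_Y(\log D)$ by weight. Its graded piece of weight $\mu$ is semistable of slope $\mu$, because reflexive tensor products of $\alpha$-semistable sheaves are semistable by \cite[Theorem 4.2]{GKP16}.

Order the monomials first by weight and then lexicographically. Let $\Sigma$ be the set of smallest monomials of the nonzero elements of the fiber of $\cH$. The number of elements of $\Sigma$ of weight $\mu$ is the rank of the graded piece of $\cH$ of weight $\mu$. By semistability,
\[
c_1(\cH)\cdot\alpha\le\sum_{i=1}^d\mu_i\sum_{x^a\in\Sigma}a_i.
\]
If $x^a$ is the smallest monomial of $p$ and $a_i>0$, then $x^a/x_i$ is the smallest monomial of $\partial p/\partial x_i$. So $\Sigma$ is closed under taking divisors. For fixed $i$, it is thus a disjoint union of strings $x^b,x^bx_i,\dots,x^bx_i^l$ with $b_i=0$ and $l\le n$. The average of $a_i$ on each string is at most $n/2$. Hence $\sum_{x^a\in\Sigma}a_i\le n\rho/2$, and the lemma follows.
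\end{proof}

Next, we pass from single forms to sheaves of forms by Viehweg's fiber product trick \cite{Vie83}.

\begin{prop}\label{prop:determinant}
Let $\tau\colon Y'\to Y$ be a generically finite surjective morphism from a smooth projective variety. Let $\cE$ be a coherent subsheaf of rank $r>0$ of the constant sheaf $R_m\otimes_{\C(Y)}\C(Y')$ on $Y'$. Assume that, for every prime divisor $P'\subseteq Y'$ not contracted by $\tau$, the sections of $\cE$ near $P'$ are bounded along $P'$. Let $L:=\tau_*c_1(\cE)/\deg\tau$.
\begin{enumerate}
\item If $L$ is big, then $K_Y+D$ is big.
\item If $L+c(K_Y+D)$ is pseudoeffective for some rational $c>0$, then $K_Y+D$ is pseudoeffective.
\item If $K_Y+D$ is pseudoeffective, then so is $\frac{mnr}{2}(K_Y+D)-L$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a basis $\sigma_1,\dots,\sigma_r$ of the generic stalk of $\cE$. Let $B'$ be the divisor of the rational section $\sigma_1\wedge\dots\wedge\sigma_r$ of $\det\cE$, and let
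\[
\delta:=\sum_{\pi\in\mathfrak S_r}\operatorname{sgn}(\pi)\,\sigma_{\pi(1)}\boxtimes\dots\boxtimes\sigma_{\pi(r)}.
\]
This is a nonzero relative $m$-canonical form on $X^{(r)}$, defined over $\C(Y')$. The product $\Nm(\delta)$ of its $\deg\tau$ conjugates is a nonzero form of degree $m\deg\tau$, defined over $\C(Y)$.

Fix a prime divisor $P\subseteq Y$. Choose $\gamma\in\C(Y')$ which is a local equation of $B'$ near each of the finitely many prime divisors $P'$ dominating $P$. Near such a $P'$, the form $\delta/\gamma$ is a unit times the alternating sum built from a local basis of $\cE$. So it is bounded along $P'$ by Lemma \ref{lem:bounded}(1) and (3). We apply Lemma \ref{lem:bounded}(1) and (2) on a model of the Galois closure of $\C(Y')/\C(Y)$, and we find that $\Nm(\delta)/\Nm(\gamma)$ is bounded along $P$. Moreover, $\Nm(\gamma)$ is a local equation of $\tau_*B'$ near $P$.

Thus Proposition \ref{prop:VZ} applies to $X^{(r)}\to V$, the form $\Nm(\delta)$ and the divisor $\tau_*B'$. It gives a graded subsheaf $\cH\subseteq\bigoplus_{k\le rn}\Sym^k\Omega^1_Y(\log D)$ of rank $\rho>0$ such that $c_1(\cH)-\frac\rho mL$ is pseudoeffective. Since $\cH$ is graded, every positive power of $\det\cH$ injects into a tensor power of $\Omega^1_Y(\log D)$. So (1) and (2) follow from Theorem \ref{thm:CP}(2). Part (3) follows from Lemma \ref{lem:degree}, with $rn$ in place of $n$.
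\end{proof}

We are ready to prove the main theorems.

\begin{proof}[Proof of Theorem \ref{thm:arakelov}]
By Proposition \ref{prop:stalk}, we can apply Proposition \ref{prop:determinant} to $\cE$ with $\tau$ the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We can assume that $\Var(f)>0$. We use semistable reduction in codimension one, see \cite{KKMS73} and \cite[Section 6]{Vie83}. It gives a generically finite surjective morphism $\tau\colon Y'\to Y$ from a smooth projective variety, and a smooth projective model $f'\colon X'\to Y'$ of the base change of $f$, such that $f'^*P'$ is reduced and snc near every prime divisor $P'$ not contracted by $\tau$. By \cite[Theorem 1.1]{Kaw85}, since the geometric generic fiber has a good minimal model, there is $m\ge1$ such that $\cE:=f'_*\omega_{X'/Y'}^{\otimes m}$ satisfies
\[
\kappa(Y',\det\cE)\ge\Var(f')=\Var(f).
\]

A regular pluricanonical form on the generic fiber of $f'$ is regular on every smooth birational model of that fiber. So $\cE$ is a subsheaf of $R_m\otimes\C(Y')$. If $\sigma$ is a section of $\cE$ near $P'$ as above, then $\sigma\otimes\epsilon_{P'}^m$ is a section of $\omega_{X'}(f'^*P')^{\otimes m}$. Thus $\sigma$ is bounded along $P'$, and Proposition \ref{prop:determinant} applies.

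We have $\kappa(L)\ge\kappa(\det\cE)$. To see this, take the Stein factorization of $\tau$. A birational pushforward does not decrease the Iitaka dimension, and $\pi^*\pi_*G\ge G$ for a finite morphism $\pi$ to $Y$ and an effective divisor $G$. Hence $\kappa(L)\ge\Var(f)$. Now (1) follows from Proposition \ref{prop:determinant}(1), and (2) follows from Proposition \ref{prop:determinant}(3) and \eqref{eq:nakayama}.
\end{proof}

It remains to prove the two further consequences.

\begin{proof}[Proof of Corollary \ref{coro:superadditivity}]
Let $R\subseteq H^0(\bar X,m(K_{\bar X}+\Delta))$ be the space of logarithmic $m$-canonical forms of a resolution of $U$. Choose $m$ such that $R\ne0$ and the image $I$ of the associated rational map has dimension $\bk(U)$. A nonzero element of $R$ gives an inclusion $\cO_Y(-m(K_Y+D))\subseteq\cF_m$. By Propositions \ref{prop:stalk} and \ref{prop:determinant}(2), $K_Y+D$ is pseudoeffective.

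For general $y$, let $I_y\subseteq I$ be the closure of the image of $U_y$. Then $\dim I_y\le\bk(U_y)$. The $I_y$ form a bounded family, so there is $l$ such that each of them is cut out by forms of degree $l$. Let $\cE$ be the image of
\[
\Sym^lR\otimes\cO_Y\longrightarrow\cF_{ml}\otimes\cO_Y\bigl(ml(K_Y+D)\bigr).
\]
This quotient defines a rational map $\psi$ from $Y$ to a Grassmannian, given by sections of $\det\cE$. For general $y$, the kernel at $y$ is the space of forms of degree $l$ vanishing on $I_y$. So $\psi(y)$ determines $I_y$. As the $I_y$ sweep out a dense subset of $I$, we get
\[
\bk(U)=\dim I\le\dim I_y+\dim\psi(Y)\le\bk(U_y)+\kappa(\det\cE).
\]
By Theorem \ref{thm:arakelov}(2), $c(K_Y+D)-c_1(\cE)$ is pseudoeffective for some $c>0$. We conclude by \eqref{eq:nakayama}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one-forms}]
We follow the strategy of \cite{PS14}, with Corollary \ref{coro:pushforward} as the new input. We can assume that $\bk(X^\circ)\ge0$.

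Choose an snc pair $(\bar X,\Delta)$, projective over $X$, such that $\bar X\setminus\Delta\to X^\circ$ is proper and birational and the Iitaka fibration $\phi$ of $K_{\bar X}+\Delta$ is a morphism. The quasi-Albanese map of a variety with $\bk=0$ is dominant by \cite[Theorem 28]{Kaw81}. So the very general fiber of $\phi$ maps onto a translate of an abelian subvariety $A_0\subseteq A$. Since $A$ has countably many abelian subvarieties, $A_0$ does not depend on the fiber. We have $\dim A_0\le\dim X-\bk(X^\circ)$. It therefore suffices to show that every one-form on $A/A_0$ has a zero on some stratum, because then $\Gamma$ injects into $H^0(A_0,\Omega^1_{A_0})$.

Replace $A$ by $A/A_0$, and let $H$ be a symmetric ample divisor on $A$. The general fibers of $\phi$ are now contracted in $A$. Thus $K_{\bar X}+\Delta-l^{-2}a^*H$ is $\Q$-linearly equivalent to an effective divisor for $l\gg0$. We replace $X$ by an irreducible component of its base change under the multiplication $[l]\colon A\to A$, with the induced stratification. It is enough to find the zeros there. Since $[l]^*H\sim l^2H$, we can then assume that $m(K_{\bar X}+\Delta-a^*H)$ has a nonzero section for some $m\ge1$.

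Move $H$ in its linear equivalence class so that its support does not contain $a(X)$. The section is a rational $m$-canonical form $s$ such that $s/a^*\gamma^m$ is admissible wherever $\gamma$ is a local equation of $H$. Choose an affine variety $Z$, \'etale over $X^\circ\setminus a^{-1}(\Supp H)$, on which $s=\eta^m$, and let $g\colon Z\to A$ be the induced morphism. The roots $\eta/g^*\gamma$ glue to a nonzero section $u$ of $F_0\cM_g\otimes\cO_A(-H)$.

Write $T^*A=A\times\Omega$ with $\Omega=H^0(A,\Omega^1_A)$, and let $p$ be the projection to $\Omega$. Let $\cG$ and $\cG'$ be the coherent sheaves on $T^*A$ associated with the graded modules of $\cM_g$ and of its dual Hodge module. We use two results of Saito's theory, see \cite[Section 2]{PS13}. First, $\cG\cong R\mathcal Hom(\cG',\cO_{T^*A})[\dim A]$ up to the action of $-1$ on $\Omega$. Second, $H^i(A,\gr^F_k\cM\otimes\cO_A(H))=0$ for $i>0$, for all $k$ and every mixed Hodge module $\cM$ on $A$. By the second, $Rp_*\cG'(H)$ is a sheaf in degree zero. By the first and Grothendieck duality, $p_*\cG(-H)$ is the dual of that sheaf up to the action of $-1$. Hence it is torsion-free.

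Therefore the support of $u$ in $T^*A$ dominates $\Omega$. Since $p$ is proper, it maps onto $\Omega$. This support is locally $\MS_g(\eta/g^*\gamma)$. By Corollary \ref{coro:pushforward}, every element of $\Omega$ has a zero on some stratum.
\end{proof}

\section{Counterexamples}\label{sec:counterexamples}

Both examples are built from elliptic surfaces.

\begin{proof}[Proof of Theorem \ref{thm:counterexamples}]
Let $V:=\mathbb A^1\setminus\{1/4\}\cong\mathbb G_m$ with coordinate $t$. Let $X\subseteq\PP^2\times V$ be the family of cubics
\[
y^2=x\bigl(x^2+(1-2t)x+t^2\bigr).
\]
Its discriminant is a constant multiple of $t^4(1-4t)$. So the only singular fiber over $V$ is the nodal cubic over $t=0$, whose node is $x=y=0$. The $j$-invariant has a pole at $t=0$, and thus $\Var(f)=1$. Let $S:=\{x=y=0\}$. Both $S$ and $X\setminus S$ are smooth over $V$.

Condition (a) only has to be checked at the origin, since $X$ is smooth elsewhere. With $u:=x-t$, the equation of $X$ is $G=y^2-x^2-xu^2$. In the coordinates $(x,y,t)$, we have
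\[
G_t=2xu,\qquad G_x+G_t=-(2x+u^2),\qquad G_y=2y.
\]
On $X$, we have $(2x+u^2)^2-4y^2=u^4$. It follows that $|u|^2=O(|dG|)$, and then that $|x|=O(|dG|)$. Hence $|G_t|/|dG|=O(|u|)$ tends to zero at the origin. So every limit of tangent planes contains the tangent line $\C\partial_t$ of $S$, which is condition (a). However, $V$ is not of log general type.

For the second assertion, take the elliptic surface over $Y=\PP^1$ given by the Hesse pencil. It is semistable with four singular fibers, and its Hodge bundle has degree one. Let $D$ consist of the four critical values, so that $\deg(K_Y+D)=2$. Let $X\to V$ be the $n$-fold fiber product of the smooth part of the family, with a single stratum. By Lemma \ref{lem:bounded}(3) and Proposition \ref{prop:stalk}, $\cF_m$ contains the $mn$-th power of the Hodge bundle. Its degree is $mn=\frac{mn}{2}\deg(K_Y+D)$, so the constant cannot be lowered.
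\end{proof}

\end{document}
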